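\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{setup}[theorem]{Set-up}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\sZ}{\mathcal{Z}}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\lin}{lin}
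\DeclareMathOperator{\id}{id}

\title{On the rationality locus of a smooth projective family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the set of rational fibres in a smooth family of complex projective varieties can be the union of the modular curves whose levels run through any computably enumerable set of primes. The same construction gives a single one-parameter family over $\Q$ for which no algorithm decides whether the fibre over a given algebraic number is rational.
\end{abstract}

\maketitle

\section{Introduction}

In a smooth projective family of curves or surfaces, either every fibre is rational or none is. Hassett, Pirutka and Tschinkel \cite{HPT18} discovered that this fails for fourfolds: they found a family whose very general fibre is irrational, although the fibres over a dense union of Noether--Lefschetz loci are rational. It is therefore natural to ask what the set of rational fibres can look like.

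\begin{definition}
A family is a smooth projective morphism $\pi\colon X\to T$ with geometrically connected fibres over a smooth variety $T$. Its rationality locus is
$$
\Rat(X/T):=\{t\in T(\C)\mid X_t \text{ is rational}\}.
$$
\end{definition}

By de Fernex--Fusi \cite{dFF13} and the specialisation theorem of Kontsevich--Tschinkel \cite{KT19} (see \cite{NS19} for stable rationality), the rationality locus is a countable union of closed subvarieties. In the classical examples one expects a simple rule that selects these subvarieties. For cubic fourfolds they should be the Hassett divisors whose discriminant satisfies an explicit arithmetic condition \cite{Has00,Kuz10}. We are interested in whether some rule of this kind exists for every family.

\begin{question}\label{question}
Let $X\to T$ be a family.
\begin{enumerate}
\item[(1)] If the family is defined over $\Qbar$, is there an algorithm, which may depend on the family, that decides for $t\in T(\Qbar)$ whether $X_t$ is rational?
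\item[(2)] If $\Rat(X/T)$ is a union of Noether--Lefschetz divisors, which sets of discriminants can occur?
\end{enumerate}
\end{question}

Undecidability results in algebraic geometry are usually obtained by writing a Diophantine equation into the equations of a variety, see \cite{KR92,Eis04} and the survey \cite{Poo14}. The geometric instances produced in this way have unbounded degree. In Question \ref{question}(1), on the other hand, the varieties have a fixed degree in a fixed projective space and are all diffeomorphic. Our first result says that the answer is negative all the same.

\begin{theorem}\label{thm:undecidable}
There exists a family $X\to T$ defined over $\Q$, with $T$ a dense open subset of $\A^1_\Q$, such that no algorithm decides for $\lambda\in T(\Qbar)$ whether $X_\lambda$ is rational over $\Qbar$. For the same family, stable rationality and retract rationality of $X_\lambda$ are undecidable as well.
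\end{theorem}

We answer Question \ref{question}(2) for modular curves of prime level, which are Noether--Lefschetz divisors for products of two elliptic curves. For $\lambda\neq 0,1$ let $E_\lambda$ be the elliptic curve $y^2=u(u-1)(u-\lambda)$, and for a prime $N$ set
$$
Y_N:=\{(\lambda_1,\lambda_2)\mid \text{there is an isogeny } E_{\lambda_1}\to E_{\lambda_2}\text{ of degree }N\}.
$$

\begin{theorem}\label{thm:loci}
Let $S$ be a set of positive integers.
\begin{enumerate}[(a)]
\item If $S$ is computably enumerable, there is a complex family $X\to T$ over a dense open subset $T\subset \A^1\setminus\{0,1\}$ such that
$$
\Rat(X/T)=\{\lambda\in T(\C)\mid \alpha^2=-N \text{ for some }\alpha\in\End(E_\lambda),\ N\in S\}.
$$
\item Suppose that $S$ consists of primes. Then there is a complex family $X\to T$ over a dense open subset $T\subset(\A^1\setminus\{0,1\})^2$ such that
$$
\Rat(X/T)=T(\C)\cap\bigcup_{N\in S}Y_N
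$$
if and only if $S$ is computably enumerable.
\end{enumerate}
In both cases the family can be chosen so that the remaining fibres are not retract rational.
\end{theorem}

Both theorems are special cases of a statement that turns any system of equations between homomorphisms of elliptic curves into a rationality problem.

\begin{setup}\label{setup:system}
Fix $k\geq1$. A system $\sS$ consists of
\begin{itemize}
\item[-] finitely many unknowns, each with a source and a target in $\{1,\dots,k\}$;
\item[-] finitely many equations $\alpha=\id$, $\alpha+\beta=\gamma$ or $\beta\circ\alpha=\gamma$ between unknowns with matching sources and targets.
\end{itemize}
Let $\kappa$ be an algebraically closed field of characteristic $\neq2$ and let $\lambda\in(\kappa\setminus\{0,1\})^k$. We say that $\sS$ is solvable at $\lambda$ if it has a solution in which each unknown with source $i$ and target $j$ takes a value in $\Hom(E_{\lambda_i},E_{\lambda_j})$.
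\end{setup}

\begin{theorem}\label{thm:main}
In Set-up \ref{setup:system}, let $F\subset\C$ be a subfield and let $\varepsilon\in F^*$. Then there are a dense open subset $T\subset(\A^1_F\setminus\{0,1\})^k$ and a family $X\to T$ defined over $F$ with the following properties for all $\lambda\in T(\C)$.
\begin{enumerate}[(a)]
\item If $\sS$ is solvable at $\lambda$, then $X_\lambda$ is rational.
\item Let $\nu\colon\C^*\to\R$ be a valuation with $\nu(\varepsilon)>0$ and $\nu(2)=\nu(\lambda_i)=\nu(1-\lambda_i)=0$ for all $i$. If $X_\lambda$ is retract rational, then $\sS$ is solvable at the reduction $\bar\lambda$ of $\lambda$.
\end{enumerate}
\end{theorem}

The system $\sS$ is fixed once and for all. The input of the decision problem is carried by the ring $\End(E_\lambda)$, which varies with $\lambda$, and this is why the varieties stay in one family. By a generic projection we obtain the following consequence.

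\begin{corollary}\label{cor:hypersurfaces}
There are integers $d$ and $\delta$ such that rationality is undecidable for integral hypersurfaces of degree $\delta$ in $\PP^{d+1}_{\Qbar}$.
\end{corollary}

The proof has three parts, each of which builds on earlier ideas. In Section \ref{s:rationality} we attach to a system of quadratic forms over a function field a variety whose rationality is governed by the existence of a common zero. Irrationality is proved by degeneration, in the spirit of \cite{Voi15,CTP16,Tot16}, but we specialise chains of rational curves as in \cite{Kol04,Mad05} instead of zero-cycles. In Section \ref{s:elliptic} we express $\sS$ by quadratic forms. Here we adapt the use of elliptic curves by Denef \cite{Den78} and of conics by Kim and Roush \cite{KR92}. That isogeny and complex multiplication can be defined in function fields is also known in model theory, see \cite{Sca25}. In Section \ref{s:integers} we give a version of Denef's definition of $\Z$ in a quadratic ring \cite{Den75} that is uniform in the ring. The theorems are proved in Section \ref{s:proofs}.

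\section{Notation and basic definitions}

Varieties are geometrically integral. A \emph{zero} of a system of quadratic forms always means a common zero other than the origin. An overline denotes reduction with respect to a valuation.

\subsection{Retract rationality}

A variety $Z$ is \emph{retract rational} if there are a dense open subset $U\subset Z$, an open subset $U'$ of an affine space and morphisms $\iota\colon U\to U'$, $\rho\colon U'\to U$ with $\rho\circ\iota=\id$. This is a birational property.

\begin{remark}\label{rem:factor}
Let the ground field be algebraically closed. If $Z\times Z'$ is retract rational, then so is $Z$: restrict $\iota$ to a general slice $Z\times\{z'\}$, compose $\rho$ with the first projection and shrink the open sets. In particular stably rational varieties are retract rational. Recall also that rationality, stable rationality and retract rationality are unchanged by an extension of algebraically closed fields.
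\end{remark}

\subsection{Valued fields}

The first lemma is Springer's parity argument \cite{Spr55}, applied to several forms at once.

\begin{lemma}\label{lem:springer}
Let $f_1,\dots,f_m$ be quadratic forms in $n$ variables over a field $K_0$ that have no zero over $K_0$. Let $t_1,\dots,t_r$ be distinct square-free monomials in $\tau_1,\dots,\tau_s$. Then the forms
$$
\sum_{j=1}^r t_jf_i(x^j),\qquad 1\leq i\leq m,
$$
in the vector variables $x^1,\dots,x^r$ have no zero over $K_0((\tau_1))\cdots((\tau_s))$.
\end{lemma}

\begin{proof}
This field has a valuation $\omega$ with values in $\Z^s$, ordered lexicographically, which is trivial on $K_0$, has residue field $K_0$ and sends the $\tau_j$ to a basis. Suppose that $(x^1,\dots,x^r)$ is a zero. Whenever $x^j\neq0$, write $x^j=c_jy^j$ with $y^j$ integral and $\bar y^j\neq0$. The values $\omega(t_jc_j^2)$ are distinct modulo $2\Z^s$, so their minimum is attained at exactly one index $j$. Dividing by $t_jc_j^2$ and reducing gives $f_i(\bar y^j)=0$ for all $i$, a contradiction.
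\end{proof}

The second lemma is a case of the specialisation of $R$-equivalence \cite{Kol04,Mad05}. We include a proof since our valuations are not discrete.

\begin{lemma}\label{lem:chain}
Let $L$ be a field with a valuation $\nu\colon L^*\to\R$ whose value group is divisible, with valuation ring $\sO_L$ and residue field $K$. Let $\sY\subset\PP^M_{\sO_L}$ be a closed subscheme and let $\gamma\colon\PP^1_L\to\sY_L$ be a morphism. Then there are $K$-morphisms $\gamma_1,\dots,\gamma_h\colon\PP^1_K\to\sY_K$ such that
$$
\gamma_1(0)=\overline{\gamma(0)},\qquad \gamma_i(\infty)=\gamma_{i+1}(0)\ \ (1\leq i<h),\qquad \gamma_h(\infty)=\overline{\gamma(\infty)}.
$$
\end{lemma}

\begin{proof}
We may assume that $\gamma$ is not constant. Write $\gamma(\theta)=[\sum_{l=0}^Dc_l\theta^l]$ with $c_l\in L^{M+1}$ and $c_0,c_D\neq0$, so that $\gamma(0)=[c_0]$ and $\gamma(\infty)=[c_D]$. Let $\nu(c_l)$ be the least valuation of a coordinate of $c_l$, and let $0=l_0<\dots<l_h=D$ be the abscissae of the vertices of the lower convex hull of the points $(l,\nu(c_l))$.

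Fix $i$. As the value group is divisible, there are $a,b\in L^*$ such that $\nu(ba^lc_l)\geq0$ for all $l$, with equality for $l=l_{i-1},l_i$ and strict inequality for $l\notin[l_{i-1},l_i]$. The reduction of $\sum_l ba^lc_l\theta^l$ is a non-zero vector of polynomials that satisfies the equations of $\sY_K$, so it defines a morphism $\gamma_i\colon\PP^1_K\to\sY_K$. Its lowest and highest coefficients show that $\gamma_i(0)$ and $\gamma_i(\infty)$ are the reductions of $[c_{l_{i-1}}]$ and $[c_{l_i}]$.
\end{proof}

\subsection{Elliptic curves}\label{ss:elliptic}

We call a ring \emph{admissible} if it is $\Z$ or an order in an imaginary quadratic field. The endomorphism ring of an elliptic curve in characteristic zero is admissible. We will use two classical facts about a complex elliptic curve $E_\lambda$ with complex multiplication by an order in a field $K$.
\begin{itemize}
\item[-] The number $j(E_\lambda)=2^8(\lambda^2-\lambda+1)^3/\lambda^2(1-\lambda)^2$ is an algebraic integer, and its minimal polynomial can be computed from the order \cite[\S11, \S13]{Cox13}. By this formula $\lambda$ and $1-\lambda$ are units at every place of odd residue characteristic.
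\item[-] (Deuring) If the residue characteristic of such a place splits in $K$, then the geometric endomorphism ring of $E_{\bar\lambda}$ is an order in $K$ \cite[Chapter 13, Theorem 12]{Lan87}.
\end{itemize}

\subsection{Computability}

A set of integers is \emph{computably enumerable} if some algorithm lists its elements, and \emph{computable} if some algorithm decides membership in it. There are computably enumerable sets that are not computable. Neither property is affected by changing finitely many elements. We need the theorem of Davis, Putnam, Robinson and Matiyasevich, see \cite{Dav73}.

\begin{theorem}\label{thm:DPRM}
For every computably enumerable set $S\subset\Z$ there is a polynomial $G$ with integer coefficients such that an integer $N$ lies in $S$ if and only if $G(N,a_1,\dots,a_h)=0$ for some $a_1,\dots,a_h\in\Z$.
\end{theorem}

\section{Quadratic forms and rationality}\label{s:rationality}

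Let $\Omega$ be a field of characteristic zero, let $\varepsilon\in\Omega^*$, and let $f=(f_1,\dots,f_m)$ be quadratic forms in $n$ variables with coefficients in $\Omega[u]=\Omega[u_1,\dots,u_e]$. We make the following choices, which depend only on $m$, $n$ and $e$. Take $s\geq1$ with $2^s\geq m+e+s$, and put
$$
g:=e+s,\qquad r:=m+g,\qquad d:=2g+r(n-1).
$$
Take distinct square-free monomials $t_1,\dots,t_r$ in new variables $\tau_1,\dots,\tau_s$, and put
\begin{align*}
(z_1,\dots,z_g)&:=(\tau_1u_1,\dots,\tau_1u_e,\tau_1,\dots,\tau_s),\\
\ell(x)&:=x_1+\tau_1x_2+\dots+\tau_1^{n-1}x_n.
\end{align*}
We use coordinates $b=(u,\tau,w_1,\dots,w_g)$ on $\A^{2g}$ and $x=(x^1,\dots,x^r)$ on $\A^{rn}=(\A^n)^r$. Let $\sZ\subset\A^{2g}\times\A^{rn}$ be the scheme defined by
\begin{align}
\ell(x^i)&=\sum_{j=1}^rt_jf_i(x^j), & 1\leq i\leq m,\label{eq:first}\\
\varepsilon\,\ell(x^{m+j})&=w_j^2-1-z_j^4, & 1\leq j\leq g.\label{eq:second}
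\end{align}
Finally let
$$
B:=\{w_j^2=1+z_j^4\text{ for all }j,\ \ \tau_1w_1\cdots w_g\neq0\}\subset\A^{2g}.
$$
Over any field of characteristic $\neq2$, the functions $(z_j,w_j)$ identify $B$ with a dense open subset of the $g$-th power of the genus one curve $w^2=1+z^4$. So $B$ is geometrically integral, and its projection to the $(u,\tau)$-space is dominant of degree $2^g$.

The scheme $\sZ$ contains $B\times\{0\}$. Along this subvariety the Jacobian matrix of the $r$ equations with respect to $x^1_1,\dots,x^m_1,w_1,\dots,w_g$ is diagonal and invertible. Thus $\sZ$ is smooth of dimension $d$ there, and exactly one geometric component of $\sZ$ contains $B\times\{0\}$. By uniqueness it is defined over $\Omega$.

\begin{definition}
We denote this component, with its reduced structure, by $Z(f,\varepsilon)$.
\end{definition}

The next statement is a variant of the classical fact that an intersection of quadrics containing a large linear space is rational.

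\begin{proposition}\label{prop:rational}
If $f$ has a zero over $\Omega(u)$, then $Z(f,\varepsilon)$ is rational over $\Omega$.
\end{proposition}

\begin{proof}
Let $\xi\in\Omega[u]^n$ be a zero. As $\xi$ does not involve $\tau_1$, the polynomial $\ell(\xi)\in\Omega[u,\tau]$ is not zero. Over the open set $\{\ell(\xi)\neq0\}\subset\A^{2g}$ we put $\xi':=\xi/\ell(\xi)$ and write uniquely
$$
x^j=a_j\xi'+y^j,\qquad \ell(y^j)=0.
$$
The scalar $a_j$ and the last $n-1$ entries of $y^j$ are linear coordinates for $x^j$. Let $\varphi_i(x,y):=f_i(x+y)-f_i(x)-f_i(y)$. Since $f_i(\xi')=0$, the equations of $\sZ$ become
$$
a_i-\sum_{j=1}^rt_j\varphi_i(\xi',y^j)\,a_j=\sum_{j=1}^rt_jf_i(y^j),\qquad
a_{m+j}=\varepsilon^{-1}(w_j^2-1-z_j^4).
$$
These are $r$ linear equations in $a_1,\dots,a_r$, and their determinant $\Delta(b,y)$ satisfies $\Delta(b,0)=1$. Hence $(b,y)$ identifies the open subset of $\sZ$ where $\ell(\xi)\neq 0$ and $\Delta\neq0$ with a dense open subset of $\A^d$. This irreducible open subset of $\sZ$ contains the generic point of $B\times\{0\}$, so its closure is $Z(f,\varepsilon)$.
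\end{proof}

The converse holds when $\varepsilon$ is small. Informally, if $f$ has no zero, then \eqref{eq:first} keeps $x$ bounded, so \eqref{eq:second} keeps $b$ close to $B$, which contains no rational curves.

\begin{proposition}\label{prop:irrational}
Suppose that $\Omega$ is algebraically closed. Let $\nu\colon\Omega^*\to\R$ be a valuation with valuation ring $\sO$ and residue field $\kappa$ of characteristic $\neq2$. Assume that $\nu(\varepsilon)>0$ and that $f$ has coefficients in $\sO[u]$. If $Z(f,\varepsilon)$ is retract rational, then $\bar f$ has a zero over $\kappa(u)$.
\end{proposition}

\begin{proof}
We write $Z=Z(f,\varepsilon)$ and assume for a contradiction that $\bar f$ has no zero over $\kappa(u)$.

\medskip
\emph{Step 1. A valued extension of $\Omega$.}
Give $\Omega(u,\tau)$ the Gauss valuation, whose residue field is $\kappa(u,\tau)$. Extend it to the function field $\Omega(B)$ and let $L$ be the completion. The residues of the $w_j$ generate the field $K:=\kappa(B)$, of degree $2^g$ over $\kappa(u,\tau)$. Since $[\Omega(B):\Omega(u,\tau)]=2^g$, the fundamental inequality shows that $L$ has residue field $K$ and value group $\nu(\Omega^*)$. This group is non-zero and divisible. The generic point of $B$ gives a point $\beta\in B(L)$ whose reduction $\bar\beta\in B(K)$ is the generic point of $B_\kappa$.

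Every $1+z_j^4$ is a square in $\kappa(u)[[\tau_1,\dots,\tau_s]]$. Thus $K$ embeds over $\kappa(u,\tau)$ in $\kappa(u)((\tau_1))\cdots((\tau_s))$, and by Lemma \ref{lem:springer}
\begin{equation}\label{eq:anisotropic}
\text{the forms }\textstyle\sum_jt_j\bar f_i(x^j),\ 1\leq i\leq m,\text{ have no zero over }K.
\end{equation}

\medskip
\emph{Step 2. Rational curves in the special fibre.}
Homogenising \eqref{eq:first} and \eqref{eq:second} separately in $b$ and in $x$, we obtain a closed subscheme $\sY\subset\PP^{2g}\times\PP^{rn}$ over the valuation ring of $L$. Let $\eta$ be the additional coordinate on $\PP^{rn}$. Over $\A^{2g}\subset\PP^{2g}$ the special fibre $\sY_K$ is given by
\begin{equation}\label{eq:special}
\eta\,\ell(x^i)=\sum_jt_j\bar f_i(x^j),\qquad \eta\,(w_j^2-1-z_j^4)=0.
\end{equation}

\emph{Claim.} If $c\colon\PP^1_K\to\sY_K$ is a $K$-morphism and $c(0)$ lies over $\bar\beta$, then $c(\infty)$ lies over $\bar\beta$.

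\emph{Proof of the Claim.} The point $c(0)$ is $K$-rational, so \eqref{eq:anisotropic} and the first equations in \eqref{eq:special} show that $\eta\neq0$ at $c(0)$. By the remaining equations, the pull-backs of $z_j$ and $w_j$ under $c$ are rational functions on $\PP^1_K$ satisfying $w_j^2=1+z_j^4$. A map from $\PP^1$ to a curve of genus one is constant, so all these functions are constant. In particular the $\tau_j$ are constant along $c$, and so are the $u_j=z_j/\tau_1$, because $\tau_1\neq0$ at $\bar\beta$. Thus the projection of $c$ to $\PP^{2g}$ is constant, which proves the claim.

\medskip
\emph{Step 3. Conclusion.}
Let $U\subset Z$, $\iota$ and $\rho$ be as in the definition of retract rationality. The point $(\beta,0)\in Z(L)$ is smooth and $L$ is complete. By the implicit function theorem every neighbourhood of this point in $Z(L)$ is Zariski dense in $Z_L$. So there is a point $P\in U(L)$ with integral coordinates and reduction $(\bar\beta,0)$. Choose also a point $P'\in U(\Omega)$. The rational map
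$$
\theta\longmapsto\rho\left(\frac{\iota(P)+\theta\,\iota(P')}{1+\theta}\right)
$$
is defined at $0$ and $\infty$, and extends to a morphism $\gamma\colon\PP^1_L\to\sY_L$ with $\gamma(0)=P$ and $\gamma(\infty)=P'$. By Lemma \ref{lem:chain} and the Claim, the reduction of $P'$ lies over $\bar\beta$. However $P'$ is defined over $\Omega$, so its reduction is defined over $\kappa$, whereas the coordinate $\tau_1$ of $\bar\beta$ is transcendental over $\kappa$. This is a contradiction.
\end{proof}

\section{Homomorphisms of elliptic curves and quadratic forms}\label{s:elliptic}

Let $\Lambda$ be the ring obtained from $\Z[\lambda_1,\dots,\lambda_k]$ by inverting $2$, the $\lambda_i$ and the $1-\lambda_i$. For a field $\kappa$ of characteristic $\neq2$, a point $\lambda\in(\kappa\setminus\{0,1\})^k$ is the same as a homomorphism $\Lambda\to\kappa$. We write $f_\lambda$ for the corresponding specialisation of a system of forms $f$. The aim of this section is the following result.

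\begin{proposition}\label{prop:forms}
In Set-up \ref{setup:system} there is a finite system $f$ of quadratic forms with coefficients in $\Lambda[u_1,\dots,u_{2k}]$ with the following property. For every algebraically closed field $\kappa$ of characteristic $\neq2$ and every $\lambda\in(\kappa\setminus\{0,1\})^k$, the system $\sS$ is solvable at $\lambda$ if and only if $f_\lambda$ has a zero over $\kappa(u_1,\dots,u_{2k})$.
\end{proposition}

Given $\kappa$ and $\lambda$, we write $E_i=E_{\lambda_i}\subset\PP^2$ and
$$
W:=\prod_{i=1}^k(E_i\times E_i),
$$
and we denote by $p_i,p_i'\colon W\to E_i$ the two projections. A point $P\in E_j(\kappa(W))$ is a morphism $W\to E_j$, and $\lin(P):=P-P(0)$ is a homomorphism. For $P\in E_j(\kappa(W))$ and $P'\in E_i(\kappa(W))$ we write
$$
P\parallel P'\quad\text{if}\quad (P,P')\colon W\to E_j\times E_i\text{ is not surjective.}
$$
This relation depends only on $\lin(P)$ and $\lin(P')$.

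\begin{lemma}\label{lem:parallel}
Let $q\colon W\to E_i$ be a homomorphism that has a homomorphism as a right inverse, and let $P\in E_j(\kappa(W))$. Then $P\parallel q$ if and only if $\lin(P)=\alpha\circ q$ for some $\alpha\in\Hom(E_i,E_j)$.
\end{lemma}

\begin{proof}
We have $W\simeq\ker(q)\times E_i$, so $\ker(q)$ is an abelian variety. If $\lin(P)$ vanishes on $\ker(q)$, then it factors through $q$ and the image of $(P,q)$ is a curve. Otherwise $\lin(P)$ maps $\ker(q)$ onto $E_j$, and $(P,q)$ is surjective.
\end{proof}

As in \cite{KR92}, the relation $\parallel$ is detected by a conic.

\begin{lemma}\label{lem:conic}
Let $P=[U:Y:V]\in E_j(\kappa(W))$ and $P'=[U':Y':V']\in E_i(\kappa(W))$, where $u=U/V$ and $y=Y/V$ are the affine coordinates. Then $P\parallel P'$ if and only if the form
\begin{equation}\label{eq:conic}
VV'\xi_0^2+YV'\xi_1^2+VY'\xi_2^2
\end{equation}
has a zero over $\kappa(W)$.
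\end{lemma}

\begin{proof}
If $P\parallel P'$, both points are defined over the function field of the image of $(P,P')$. This field has transcendence degree at most one over $\kappa$, so \eqref{eq:conic} has a zero by Tsen's theorem.

Suppose that $(P,P')$ is surjective. Then \eqref{eq:conic} is proportional to the pull-back of the form $\xi_0^2+y\xi_1^2+y'\xi_2^2$ on $E_j\times E_i$. Assume that it has a zero over $\kappa(W)$. By Poincar\'e reducibility there is an abelian surface $A\subset W$ on which $(\lin(P),\lin(P'))$ is an isogeny. Restricting the zero to a general translate of $A$, we obtain a zero over $\kappa(A)$ for a map $A\to E_j\times E_i$ that is an isogeny followed by a translation.

This map factors as $A\to A'\to E_j\times E_i$, where the first arrow is purely inseparable and the second is finite \'etale. The degree $h$ of the first arrow is $1$ or a power of the characteristic, so it is odd. Raising the equation to the power $h$ shows that
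$$
\big(\xi_0^h,\ y^{(h-1)/2}\xi_1^h,\ y'^{(h-1)/2}\xi_2^h\big)
$$
is a zero over $\kappa(A')$. Now $y$ and $y'$ are local parameters at the points $(0,0)$ of the two curves. Completing $A'$ at a point above this pair of points embeds $\kappa(A')$ in $\kappa((y))((y'))$. This contradicts Lemma \ref{lem:springer}, applied to the single form $x^2$ and the monomials $1,y,y'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:forms}]
\emph{Step 1. We express $\sS$ by conditions on points.}
To each unknown $\alpha$ with source $i$ and target $j$ we attach two points $P_\alpha,P'_\alpha\in E_j(\kappa(W))$, subject to
\begin{equation}\label{eq:unknown}
P_\alpha\parallel p_i,\qquad P'_\alpha\parallel p'_i,\qquad P_\alpha+P'_\alpha\parallel p_i+p'_i.
\end{equation}
By Lemma \ref{lem:parallel} these conditions say that there is a homomorphism $E_i\to E_j$, which we call $\alpha$ again, with $\lin(P_\alpha)=\alpha\circ p_i$ and $\lin(P'_\alpha)=\alpha\circ p'_i$. For each equation of $\sS$ we impose one more condition:
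\begin{itemize}
\item[-] for $\alpha=\id$ with source $i$, the condition $P_\alpha=p_i$;
\item[-] for $\alpha+\beta=\gamma$, the condition $P_\alpha+P_\beta=P_\gamma$;
\item[-] for $\beta\circ\alpha=\gamma$, where $\alpha$ has source $i$ and target $j$, the condition
$$
P_\gamma+P'_\beta\parallel P_\alpha+p'_j.
$$
\end{itemize}
The homomorphism $\alpha\circ p_i+p'_j$ has a right inverse, namely the inclusion of the second copy of $E_j$. So by Lemma \ref{lem:parallel} the last condition says that
$$
\gamma\circ p_i+\beta\circ p'_j=\delta\circ(\alpha\circ p_i+p'_j)
$$
for some homomorphism $\delta$. As $p_i$ and $p'_j$ are projections to different factors of $W$, this means $\delta=\beta$ and $\gamma=\beta\circ\alpha$.

Thus points satisfying all the conditions give a solution of $\sS$. Conversely, a solution of $\sS$ gives such points, namely $P_\alpha=\alpha\circ p_i$ and $P'_\alpha=\alpha\circ p'_i$.

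\medskip
\emph{Step 2. We write the conditions as quadratic forms.}
Put $\lambda_{k+i}:=\lambda_i$ and
$$
R:=\Lambda[u_1,y_1,\dots,u_{2k},y_{2k}]\big/\big(y_i^2-u_i(u_i-1)(u_i-\lambda_i)\big)_{1\leq i\leq 2k}.
$$
Then $\kappa(W)=R\otimes_{\Lambda[u]}\kappa(u)$, and $p_i=[u_i:y_i:1]$, $p'_i=[u_{k+i}:y_{k+i}:1]$.

Introduce a new point for each sum that occurs in Step 1, and a point $[\xi_0:\xi_1:\xi_2]\in\PP^2$ for each occurrence of $\parallel$. The graph of addition on the $i$-th curve is a closed subscheme of $(\PP^2_\Lambda)^3$. Together with Lemma \ref{lem:conic}, this turns the conditions of Step 1 into finitely many multihomogeneous equations on a product of projective planes. They have coefficients in $R$ and do not depend on $\kappa$ or $\lambda$.

Under a Segre--Veronese embedding of sufficiently high degree these equations become linear, while the product of planes is cut out by quadrics with integer coefficients. These quadrics and the squares of the linear forms are a system $f'$ of quadratic forms over $R$. By construction $f'_\lambda$ has a zero over $\kappa(W)$ if and only if $\sS$ is solvable at $\lambda$.

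\medskip
\emph{Step 3. We restrict scalars.}
The ring $R$ is a free $\Lambda[u]$-module of finite rank. Expand each variable of $f'$ in a basis, and then expand the values of the forms in the same basis. The coefficients are a system $f$ of quadratic forms over $\Lambda[u]$, and the zeros of $f_\lambda$ over $\kappa(u)$ correspond bijectively to the zeros of $f'_\lambda$ over $\kappa(W)$.
\end{proof}

\section{Integers in endomorphism rings}\label{s:integers}

To apply Theorem \ref{thm:DPRM} inside $\End(E_\lambda)$ we need equations that single out $\Z$ and are the same for all $\lambda$. We use Pell equations, following Denef \cite{Den75}.

We view an admissible ring $O$ as a subring of $\C$. It is stable under complex conjugation, which we denote by $\sigma$. We have $O\cap\R=\Z$, and the non-zero elements of $O$ have absolute value at least one. Moreover $1$ and $\sqrt2$ are linearly independent over $O$. Let $D(O)$ be the set of all $Y\in O$ such that
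$$
x^2-2y^2=1,\qquad (x+y\sqrt2)^{24}=X+Y\sqrt2
$$
for some $x,y,X\in O$. After expanding, these are three polynomial equations with integer coefficients.

\begin{lemma}\label{lem:integers}
Let $O$ be an admissible ring and let $a\in O$. Then $a\in\Z$ if and only if there are $Y,Y'\in D(O)$ and $c_1,\dots,c_5\in O$ such that
\begin{equation}\label{eq:pell}
Yc_1=(2c_2-1)(3c_3-1),\qquad Y=3(2a+1)c_4,\qquad Y'=(2a+1)Y+Y^2c_5.
\end{equation}
\end{lemma}

\begin{proof}
We first show that $D(O)\subset\Z$. If $x^2-2y^2=1$, then $\zeta=x+y\sqrt2$ is a unit in a Galois extension of $\Q$ whose group has exponent two. All conjugates of the algebraic integer $\zeta/\sigma(\zeta)$ have absolute value one, so it is a root of unity. If $h$ is its order, then $(\Z/h)^*$ has exponent at most two, so $h$ divides $24$. Hence $\zeta^{24}=X+Y\sqrt2$ is real, which forces $\sigma(Y)=Y$, that is $Y\in\Z$.

Put $b:=2a+1$ and suppose that \eqref{eq:pell} holds. The first equation gives $Y\neq0$, since $O$ contains neither $1/2$ nor $1/3$. The second then gives $|b|\leq|Y|/3$. As $Y$ and $Y'$ are real, the third gives
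$$
|Y|\cdot|c_5-\sigma(c_5)|=|b-\sigma(b)|\leq2|Y|/3.
$$
Therefore $c_5-\sigma(c_5)=0$. So $b$ is real and $a\in\Z$.

Conversely let $a\in\Z$, so that $b$ is odd. Choose $h\geq1$ such that
$$
X+Y\sqrt2:=(3+2\sqrt2)^{24h}\equiv1\pmod{3b}
$$
in $\Z[\sqrt2]$, and put $X'+Y'\sqrt2:=(X+Y\sqrt2)^b$. Then $Y,Y'\in D(O)$, and $Y$ is a positive multiple of $3b$. If $b>0$, the binomial formula and $X^2\equiv1\pmod{Y^2}$ give $Y'\equiv bX^{b-1}Y\equiv bY\pmod{Y^2}$. Replacing $b$ by $-b$ changes the sign of $Y'$, so the congruence also holds for $b<0$. Finally, choose $c_2\in\Z$ such that $2c_2-1$ is the odd part of $Y$, and $c_3\in\Z$ such that $3c_3-1$ is divisible by the largest power of $2$ dividing $Y$. Then $Y$ divides $(2c_2-1)(3c_3-1)$.
\end{proof}

\begin{corollary}\label{cor:membership}
Let $S\subset\Z$ be computably enumerable. There is a system $\sS_S$ as in Set-up \ref{setup:system}, with $k=1$ and with a distinguished unknown $N$, such that for every admissible ring $O$ the values of $N$ in the solutions of $\sS_S$ in $O$ are exactly the elements of $S$.
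\end{corollary}

\begin{proof}
Take the equation $G(N,a_1,\dots,a_h)=0$ of Theorem \ref{thm:DPRM} and add the equations of Lemma \ref{lem:integers} for each of $N,a_1,\dots,a_h$. By introducing unknowns for intermediate results, polynomial equations with integer coefficients can be rewritten as equations $\alpha=1$, $\alpha+\beta=\gamma$ and $\beta\alpha=\gamma$.
\end{proof}

\section{Families with prescribed rationality locus}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f$ be given by Proposition \ref{prop:forms}. Put $T_0:=(\A^1_F\setminus\{0,1\})^k$ and apply the construction of Section \ref{s:rationality} over the field $F(T_0)$. Let $Z_0$ be the closure of $Z(f,\varepsilon)$ in $T_0\times\A^{2g}\times\A^{rn}$. It contains $T_0\times B\times\{0\}$.

Over a dense open subset $T\subset T_0$ the geometric fibres of $Z_0$ are integral of dimension $d$ \cite[9.5.5, 9.7.7]{EGAIV}. For $\lambda\in T(\C)$ the fibre satisfies \eqref{eq:first} and \eqref{eq:second} for $f_\lambda$ and contains $B\times\{0\}$, so it is $Z(f_\lambda,\varepsilon)$. By Hironaka's theorem the generic fibre has a smooth projective model. We spread out this model, together with an isomorphism between dense open subsets. After shrinking $T$ we obtain a family $X\to T$ such that $X_\lambda$ is birational to $Z(f_\lambda,\varepsilon)$ for all $\lambda\in T(\C)$.

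Now (a) follows from Propositions \ref{prop:forms} and \ref{prop:rational}. In (b) the residue field $\kappa$ is algebraically closed of characteristic $\neq2$, the forms $f_\lambda$ have integral coefficients, and their reduction is $f_{\bar\lambda}$. So (b) follows from Propositions \ref{prop:irrational} and \ref{prop:forms}.
\end{proof}

\subsection{Exact loci over the complex numbers}

\begin{proposition}\label{prop:exact}
In Set-up \ref{setup:system} there is a complex family $X\to T$ over a dense open subset of $(\A^1\setminus\{0,1\})^k$ such that $X_\lambda$ is rational if $\sS$ is solvable at $\lambda$, and is not retract rational otherwise.
\end{proposition}

\begin{proof}
Choose $\varepsilon_0,\dots,\varepsilon_k\in\C$ algebraically independent over $\Q$. Let $X^{(0)},\dots,X^{(k)}$ be the corresponding families from Theorem \ref{thm:main}, and let $X\to T$ be their fibre product over the intersection of their bases. If $\sS$ is solvable at $\lambda$, then $X_\lambda$ is a product of rational varieties.

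Suppose that $X_\lambda$ is retract rational. By Remark \ref{rem:factor} so is each $X^{(i)}_\lambda$. The algebraic closure $F_0\subset\C$ of $\Q(\lambda)$ has transcendence degree at most $k$, so some $\varepsilon_i$ is transcendental over $F_0$. Extend the $\varepsilon_i$-adic valuation of $F_0(\varepsilon_i)$ to a valuation $\nu\colon\C^*\to\R$. By Theorem \ref{thm:main}(b) the system $\sS$ is solvable at $\bar\lambda$. Since $\nu$ is trivial on $F_0$, both $\C$ and the residue field are extensions of $F_0$. Homomorphisms of elliptic curves do not change under an extension of algebraically closed fields, so $\sS$ is solvable at $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loci}]
(a) Apply Proposition \ref{prop:exact} to the system $\sS_S$ of Corollary \ref{cor:membership}, enlarged by an unknown $\alpha$ and equations expressing $\alpha^2+N=0$.

(b) Suppose that $S$ is computably enumerable. Take $k=2$, and let all unknowns of $\sS_S$ have source and target $1$. Add an unknown $\alpha$ from $1$ to $2$, an unknown $\beta$ from $2$ to $1$, and the equation $\beta\circ\alpha=N$. We apply Proposition \ref{prop:exact} and remove from the base the curve $j(E_{\lambda_1})=j(E_{\lambda_2})$.

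If $\lambda\in Y_N$ with $N\in S$, an isogeny of degree $N$ and its dual give a solution. Conversely, in a solution we have $N\in S$ and $\deg(\alpha)\deg(\beta)=N^2$. Neither degree is one, since the two curves are not isomorphic. As $N$ is prime, we get $\deg(\alpha)=N$ and $\lambda\in Y_N$.

Suppose now that a family with the stated rationality locus exists. It is defined over a finitely generated field $F\subset\C$. Choose $x\in\C$ transcendental over $F$ and let $F'\subset\C$ be the algebraic closure of $F(x)$. The field $F'$ has a computable presentation. Using the modular polynomial, we compute for every prime $N$ an element $\mu_N\in F'$ with $(x,\mu_N)\in Y_N$. This point lies on no other $Y_{N'}$: otherwise $E_x$ would have an endomorphism of degree $NN'$, whereas $\End(E_x)=\Z$. In particular the $\mu_N$ are distinct, so $(x,\mu_N)\in T$ for all but finitely many $N$. For these primes, $N\in S$ if and only if the fibre over $(x,\mu_N)$ is rational over $F'$. Rationality can be confirmed by searching through all pairs of rational maps to and from projective space and testing whether they are mutually inverse. Hence $S$ is computably enumerable.
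\end{proof}

\subsection{An undecidable family over the rational numbers}

Over $\Q$ no transcendental $\varepsilon$ is available, so we take $\varepsilon=3$. Reduction modulo $3$ creates new endomorphisms in general. We therefore test the family only at parameters whose endomorphism algebra is preserved by the reduction.

\begin{proof}[Proof of Theorem \ref{thm:undecidable}]
Let $\mathcal P$ be the infinite computable set of primes congruent to $2$ modulo $3$. Choose a subset $S\subset\mathcal P$ that is computably enumerable but not computable. Let $\sS$ be the system $\sS_S$ together with $\alpha^2+N=0$, and let $X\to T$ be the family given by Theorem \ref{thm:main} for $F=\Q$ and $\varepsilon=3$.

For $p\in\mathcal P$ we can compute $\lambda_p\in\Qbar$ such that $\End(E_{\lambda_p})=\Z[\sqrt{-p}]$, see Subsection \ref{ss:elliptic}. These numbers are distinct, so all but finitely many lie in $T$. Let $p$ be such that $\lambda_p\in T$.

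If $p\in S$, then $\sS$ is solvable at $\lambda_p$ by Corollary \ref{cor:membership}, and $X_{\lambda_p}$ is rational.

Conversely, suppose that $X_{\lambda_p}$ is retract rational. Extend the $3$-adic valuation to a valuation $\nu\colon\C^*\to\R$. By Subsection \ref{ss:elliptic} we have $\nu(\lambda_p)=\nu(1-\lambda_p)=0$, so $\sS$ is solvable at $\bar\lambda_p$ by Theorem \ref{thm:main}(b). Since $-p\equiv1\pmod3$, the prime $3$ splits in $\Q(\sqrt{-p})$. By Deuring's theorem $\End(E_{\bar\lambda_p})$ is an order in this field, so it is admissible. By Corollary \ref{cor:membership} there is $N\in S$ such that $-N$ is a square in $\Q(\sqrt{-p})$. As $N$ and $p$ are primes, we get $p=N\in S$.

Thus for all but finitely many $p\in\mathcal P$, each of the properties rational, stably rational and retract rational holds for $X_{\lambda_p}$ if and only if $p\in S$. An algorithm for any of them would make $S$ computable.
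\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hypersurfaces}]
The generic fibre of the family of Theorem \ref{thm:undecidable} is birational over $\Q(\lambda)$ to a geometrically integral hypersurface in $\PP^{d+1}$, say of degree $\delta$. For all but finitely many $\lambda\in T(\Qbar)$ its equation specialises to the equation of an integral hypersurface of degree $\delta$ that is birational to $X_\lambda$. We conclude by Theorem \ref{thm:undecidable}.
\end{proof}

\begin{remark}
Our families have very large dimension, and we have not tried to estimate it. The proof of Theorem \ref{thm:undecidable} determines the rationality locus only at the points $\lambda_p$, whose degrees over $\Q$ are unbounded. We do not know whether rationality can be undecidable for the fibres over the $\Q$-points of a fixed base, nor whether $\Z\subset\A^1$ is a rationality locus.
\end{remark}

\end{document}
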